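# Schulz's law and the threshold for Wigner crystallization in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schulz predicted in 1993 that the crystalline correlations of one-dimensional electrons with $1/r$ repulsion decay like $\exp(-\kappa\sqrt{\log r})$, and that any slower repulsion produces a true Wigner crystal. We prove this decay law, with the predicted constant and averaged over distances, for the many-body ground state at low density. At every density we prove the upper bound, the two-sided law for a coarse-grained phase, and the asymptotics of the number variance up to a bounded error. For spin-polarized fermions with repulsion $r^{-s}$, $s<1$, we prove that translation symmetry is broken at every density. For $s=1$ it is never broken.

## 1. Introduction

### Previous results

Schulz [S] used bosonization and a harmonic approximation to predict that, for electrons of mass $m$, charge $e$ and mean spacing $a$ (with $\hbar=1$),

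$$\langle\rho(x)\rho(0)\rangle_{\rm osc}\approx\cos(2\pi x/a)\,\exp\Big(-\frac{4\pi}{\sqrt{2me^2a}}\sqrt{\log x}\Big).$$

He also predicted true long-range order for potentials decaying more slowly than $1/r$. The Coulomb case has been studied numerically many times [F, CSS, LD, Bon]. I know of no proof of either prediction for the many-body Schrödinger operator.

Rigorous symmetry breaking on the line has been obtained for potentials that grow at infinity.

* For classical Gibbs states with potential $-|x|$, it is due to Kunz [K] and Aizenman–Martin [AM]; see also [AGL].
* Dereudre and Digneaux [DD] showed that finite transport cost to a lattice forces symmetry breaking and number rigidity. They applied this to the classical gas with potential $-|x|^a$, $1\le a<2$. Pei [P] then proved the transport bound for $0<a<1$.
* For quantum particles with potential $-|x|$, it is due to Brascamp–Lieb [BL1] at low density and to Jansen–Jung [JJ] at all densities. Both proofs use that the potential energy is exactly quadratic in the ordered positions.

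### The model

Fix $-1<s\le1$, $\lambda>0$ and $b\ge0$. Let $v$ be smooth on $(0,\infty)$, with

$$\lambda(s+1)(r+b)^{-s-2}\le v''(r)\le\lambda(s+1)r^{-s-2},\tag{1}$$

and with all higher derivatives $O(r^{-s-2})$ at infinity. Examples with $b=0$ are $\lambda r^{-s}/s$ and, for $s=0$, $-\lambda\log r$. The standard potential of a harmonic quantum wire of width $w$, namely $\lambda\int_0^\infty e^{-kr-w^2k^2}dk$, satisfies (1) with $s=1$ and $b=Cw$.

Let $N\ge3$ be odd. Let $v_N$ be the even $N$-periodic potential with $v_N''(r)=\sum_{n\in\mathbb Z}v''(|r+nN|)$ on $(0,N)$. Up to a constant, this is the Ewald potential with neutralizing background. On the ring $\mathbb R/N\mathbb Z$ consider

$$H=-\frac12\sum_{j=1}^N\partial_j^2+\sum_{i<j}v_N(x_i-x_j),$$

acting on spin-polarized fermions. For $v=\lambda/r$ we also allow spin-$\frac12$ electrons, in any ground state. In that case $\lambda=me^2a$, so large $\lambda$ means low density.

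Let $\xi=\sum_{j\in\mathbb Z}\delta_{x_j}$ be the ground-state configuration, extended periodically and labelled increasingly as in Section 2. Put

$$S(q)=\frac1N\,\mathbb E\Big|\sum_{j=1}^Ne^{iqx_j}\Big|^2,\qquad A_p(L)=\mathbb E\Big|\frac1L\sum_{j=1}^L\exp\Big(2\pi i\,\frac{x_j+\dots+x_{j+p-1}}p\Big)\Big|^2 .$$

In particular $NA_1(N)=S(2\pi)$ is the height of the Wigner peak, which for unpolarized electrons is the $4k_F$ peak.

### New results

**Theorem 1 (Coulomb case).** *Let $s=1$ and $\kappa=4\pi/\sqrt{2\lambda}$. The constants $C$, $L_0$ and those in $O(\cdot)$ depend only on $\lambda$ and $b$.*

*(a) There is $\lambda_0=\lambda_0(b)$ such that for $\lambda\ge\lambda_0$ and integers $L_0\le L\le N$,*

$$A_1(L)=\exp\Big(-\kappa\sqrt{\log L}+O\big((\log L)^{1/4}\big)\Big).\tag{2}$$

*The same formula holds for $\frac1L\int_{-L}^L\big(1-\frac{|r|}L\big)\cos(2\pi r)\,\langle\rho(r)\rho(0)\rangle\,dr$.*

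*(b) For every $\lambda>0$ the upper bound in (2) holds. Moreover there is $p=p(\lambda,b)$ such that both bounds in (2) hold for $A_p(L)$.*

*(c) For every $\lambda>0$ and $2\le y\le N/2$,*

$$\operatorname{Var}\xi([0,y])=\frac1\pi\sqrt{\frac{2\log y}\lambda}+O(1).$$

*For integer $y$ the same formula holds for $\operatorname{Var}(x_y-x_0)$.*

*(d) For every $\lambda>0$, no limit law $\mathsf P$ of $\xi$ as $N\to\infty$ has crystalline order of any period: the translation group has no eigenfunction in $L^2(\mathsf P)$ with nonzero wave number.*

**Theorem 2 (slower decay).** *Let $-1<s<1$ and $\lambda>0$. There is $C=C(s,b)$ such that, for all bounded intervals $I$ and all $p,L\le N$,*

$$\operatorname{Var}\xi(I)\le\tfrac13+C\lambda^{-1/2},\qquad A_p(L)\ge1-C\lambda^{-1/2}p^{-(1-s)/2}.$$

*In particular, at low density there is a Bragg peak, $S(2\pi)\ge N/2$. At every density, every limit law of $\xi$ equals $\int_0^1\mathsf P_\theta\,d\theta$, where the $\mathsf P_\theta$, $0\le\theta<1$, are mutually singular translates of one $\mathbb Z$-invariant law. Every limit law is also number rigid.*

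The constant $\kappa$ is exactly Schulz's. I do not prove his formula pointwise in $r$, and I prove the lower bound with $p=1$ only at low density.

### Method

The starting point is the idea of [DD]. One matches the particles to a lattice in increasing order, expresses the transport cost in Fourier variables, and recovers the phase of the crystal by averaging displacements. For $s<1$ we show that the cost is finite. For $s=1$ it diverges like $\sqrt{\log N}$, and we follow the averaged phase from one scale to the next. The main tool is a variance inequality for ground states (Proposition 4), which I have not found in the literature.

**Conventions.** We write $\|Z\|_k=(\mathbb E|Z|^k)^{1/k}$ and $\|Z\|=\|Z\|_2$. In the proofs, constants $c,C$ depend only on $s$, $b$ and $\min(\lambda,1)$. Constants $C_\lambda$ and $O(\cdot)$ may also depend on $\lambda$.

## 2. Ordered coordinates

A wave function of finite energy vanishes when two particles meet. For polarized fermions this follows from antisymmetry. For $v=\lambda/r$ it holds for any spin, because $1/r$ is not integrable at $0$. Thus $H$ has Dirichlet conditions on each sector of fixed cyclic order.

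Parametrize such a sector by

$$x_j=j+u_j+U,\qquad U\in\mathbb R/N\mathbb Z,\quad u\in\Omega,$$

where

$$X=\Big\{u\in\mathbb R^{\mathbb Z/N\mathbb Z}:\sum_j u_j=0\Big\},\qquad\Omega=\{u\in X:\ 1+u_{j+1}-u_j>0\text{ for all }j\}.$$

The set $\Omega$ is an open simplex. The potential energy $W$ does not depend on $U$, and

$$\langle z,W''z\rangle=\sum_{j=1}^N\sum_{m\ge1}v''(x_{j+m}-x_j)\,|z_{j+m}-z_j|^2.\tag{3}$$

For fixed $N$, the function $W$ is uniformly convex on $\Omega$ and is $O(1/\operatorname{dist}(u,\partial\Omega))$. By Hardy's inequality the form domain is $H_0^1$.

The lowest state $\Psi$ in a sector is independent of $U$. It is proportional to the positive ground state $\psi$ of $-\frac12\Delta_X+W$ on $\Omega$, whose energy we call $E_0$. By uniqueness, $\psi$ is invariant under cyclic shifts of $u$. Cyclic permutations are even because $N$ is odd, so $\Psi$ has an antisymmetric extension. Hence every ground state of $H$ is a multiple of $\Psi$ in each sector and spin component.

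Consequently $u$ has density $\psi^2$, and $U$ is uniform and independent of $u$. The sequence $(u_j)$ is stationary and centred. We use the notation

$$r_m=x_m-x_0,\qquad D(m)=\operatorname{Var}r_m,\qquad G(q)=\frac1N\mathbb E\Big|\sum_{j=1}^Nu_je^{-iqj}\Big|^2 .$$

Here $\mathbb Er_m=m$, and $G$ is considered on $Q=\{q\in\frac{2\pi}N\mathbb Z:0<|q|\le\pi\}$. Also let $Q_\infty=\frac{2\pi}N\mathbb Z\setminus\{0\}$. Fourier expansion gives

$$D(m)=\frac2N\sum_{Q}(1-\cos qm)G(q),\qquad\operatorname{Var}\xi([0,y])=\frac2N\sum_{Q_\infty}(1-\cos qy)\frac{S(q)}{q^2}.\tag{4}$$

The next identity is the periodic form of Baxter's formula, which [DD] use to relate Fourier energy to transport cost.

**Lemma 3.** $\displaystyle\frac1N\sum_{Q_\infty}\frac{S(q)}{q^2}=\frac1{12}+\mathbb Eu_0^2=\frac1{12}+\frac1N\sum_QG(q).$

*Proof.* Set $\mathcal E(x)=j+\frac12+U-x$ on $(x_j,x_{j+1})$. Then $\mathcal E'=\xi-1$. Over one period,

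$$\int\mathcal E=-\sum_j u_j=0,\qquad\int\mathcal E^2=\frac13\sum_j\big[(\tfrac12-u_j)^3+(\tfrac12+u_j)^3\big]=\sum_j\big(\tfrac1{12}+u_j^2\big).$$

Apply Parseval's identity to $\mathcal E$ and to $u$. ∎

## 3. A variance inequality for ground states

We use three standard facts.

* The ground state of $-\frac12\Delta+W$ on $\mathbb R^d$, with $W$ convex and confining, is log-concave [BL2].
* If $Z$ is an affine function of a log-concave random vector, then $\|Z\|_k\le C_k\|Z\|_1$ with $C_k$ universal (Borell's lemma [Bor]).
* If $T,R\ge0$ are self-adjoint, $R$ is bounded, and $\|Rg\|\le\|Tg\|$ on the domain of $T$, then $R\le T$ as forms (the Löwner–Heinz inequality).

**Proposition 4.** *The law of $u$ is log-concave. For every smooth $F:X\to\mathbb C$,*

$$\mathbb E|F-\mathbb EF|^2\le\tfrac12\,\mathbb E\big\langle\nabla F,(W'')^{-1/2}\nabla F\big\rangle.\tag{5}$$

*Proof.* We may assume that $F$ is real and compactly supported.

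*Step 1: smooth potentials.* Suppose first that $W$ is smooth on all of $X$, with $W''$ bounded above and below by positive constants. Write the ground state as $e^{-\varphi}$, so that $A=\varphi''\ge0$. The operator $\mathcal L=-\frac12\Delta+\nabla\varphi\cdot\nabla$ satisfies $\mathbb E[f\mathcal Lh]=\frac12\mathbb E[\nabla f\cdot\nabla h]$.

As in the Helffer–Sjöstrand method [HS], let $T=\mathcal L+A$ act on vector fields. Then $\nabla\mathcal Lf=T\nabla f$. Differentiating the Schrödinger equation $\frac12\Delta\varphi-\frac12|\nabla\varphi|^2+W=E_0$ twice gives

$$\mathcal LA+A^2=W''.$$

For a smooth compactly supported vector field $g$,

$$2\,\mathbb E\langle Ag,\mathcal Lg\rangle=\sum_k\mathbb E\langle A\partial_kg,\partial_kg\rangle+\frac12\sum_{i,j}\mathbb E\big[\nabla A_{ij}\cdot\nabla(g_ig_j)\big]\ge\mathbb E\langle g,(\mathcal LA)g\rangle .$$

Therefore

$$\mathbb E|Tg|^2\ge\mathbb E|Ag|^2+2\,\mathbb E\langle Ag,\mathcal Lg\rangle\ge\mathbb E\langle g,W''g\rangle.\tag{6}$$

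The operator $T\ge0$ is essentially self-adjoint on such fields. Indeed, an $L^2$ solution of $(T+1)g=0$ is smooth. Testing against $\chi^2g$, with $\chi$ a cutoff, gives

$$\tfrac12\mathbb E|\nabla(\chi g)|^2+\mathbb E\langle\chi g,(A+1)\chi g\rangle=\tfrac12\mathbb E|\nabla\chi|^2|g|^2 .$$

Letting $\chi\to1$ with $\|\nabla\chi\|_\infty\to0$ yields $g=0$. So (6) extends to the domain of the self-adjoint closure, and Löwner–Heinz gives $T\ge(W'')^{1/2}$.

For $f\in C_c^\infty$ it follows that

$$\mathbb E\langle\nabla f,(W'')^{1/2}\nabla f\rangle\le\mathbb E\langle\nabla f,\nabla\mathcal Lf\rangle=2\|\mathcal Lf\|^2.$$

By Cauchy–Schwarz,

$$\mathbb E[F\mathcal Lf]=\tfrac12\mathbb E\langle\nabla F,\nabla f\rangle\le\Big(\tfrac12\mathbb E\langle\nabla F,(W'')^{-1/2}\nabla F\rangle\Big)^{1/2}\|\mathcal Lf\|.$$

The same cutoff argument shows that $L^2$ solutions of $\mathcal Lh=0$ are constant. Hence the functions $\mathcal Lf$ are dense in the mean-zero subspace of $L^2$, and (5) follows.

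*Step 2: approximation.* Keep $N$ fixed. Choose smooth $w_n:\mathbb R\to\mathbb R$ such that $w_n=v_N$ on $[\frac1n,N-\frac1n]$, $w_n''=n$ outside $[0,N]$, and $\inf_{n,r}w_n''(r)>0$. Put $W_n=\sum_{1\le i<j\le N}w_n(x_j-x_i)$. Step 1 applies to $W_n$; call its ground state $\psi_n$.

On every compact subset of $\Omega$, eventually $W_n=W$. So the ground-state energies have limit superior at most $E_0$. Moreover

$$w_n(r)\ge\min v_N+\tfrac n2\operatorname{dist}(r,[0,N])^2 .$$

Thus $(\psi_n)$ is bounded in $H^1$ and precompact in $L^2$, and every limit vanishes outside $\overline\Omega$. Such a limit belongs to $H_0^1(\Omega)$ and, by lower semicontinuity, has energy at most $E_0$. Hence $\psi_n\to\psi$ in $L^2$.

Log-concavity passes to the limit. So does (5), because the matrices $(W_n'')^{-1/2}$ are uniformly bounded and converge pointwise on $\Omega$. ∎

## 4. Displacement bounds and proof of Theorem 2

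For $q\in Q$ put

$$\Lambda(q)=\log(2\pi/|q|),\qquad\omega(q)=|q|\sqrt{2\lambda\Lambda(q)}.$$

**Lemma 5.** *If $s<1$, then $G(q)\le C(s,b)\lambda^{-1/2}|q|^{-(1+s)/2}$. If $s=1$, then*

$$G(q)\le\frac{1+C/\Lambda(q)}{2\omega(q)},\qquad\|r_m-m\|_k\le C_k\Big(\frac{\log2m}\lambda\Big)^{1/4}\quad(m,k\ge1).\tag{7}$$

*Proof.* We compare (3) with a deterministic electrical network, as Pei [P] does for the classical gas. Define

$$c_m=\frac{\lambda(s+1)}{\mathbb E(r_m+b)^{s+2}},\qquad\omega_-(q)^2=2\sum_{m\ge1}c_m(1-\cos qm).$$

Let $e_j=N^{-1/2}e^{iqj}$. For every $z$,

$$\omega_-^2\langle e,z\rangle=\sum_{j,m}c_m\overline{(e_{j+m}-e_j)}\,(z_{j+m}-z_j).$$

By Cauchy–Schwarz and (3),

$$\langle e,(W'')^{-1}e\rangle\le\omega_-^{-4}\sum_{j,m}\frac{c_m^2|e_{j+m}-e_j|^2}{v''(x_{j+m}-x_j)} .$$

By (1), the right side has expectation at most $\omega_-^{-2}$. Since $\langle e,(W'')^{-1/2}e\rangle\le\langle e,(W'')^{-1}e\rangle^{1/2}$, Proposition 4 and Jensen's inequality give

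$$G(q)\le\frac1{2\omega_-(q)}.$$

Borell's lemma gives $\|r_m\|_3\le Cm$. Hence $c_m\ge c(s,b)\lambda m^{-s-2}$, and

$$\omega_-^2\ge c(s,b)\,\lambda q^2\sum_{m\le\pi/|q|}m^{-s}.$$

This proves the claim for $s<1$. For $s=1$ it gives $G\le C/\omega$.

We estimate sums over $Q$ by dyadic shells, using $N^{-1}\#\{q\in Q:|q|\le t\}\le t/\pi$. For $s=1$, the shell $2^{-i-1}\pi<|q|\le2^{-i}\pi$ satisfies

$$\frac1N\sum_{\text{shell }i}G(q)\le C\big(\lambda(i+1)\big)^{-1/2}.\tag{8}$$

By (4), $D(m)\le C(\log(2m)/\lambda)^{1/2}$. Borell's lemma now gives the moment bound in (7).

That bound improves the estimate on $c_m$ to $c_m\ge2\lambda m^{-3}(1-Cm^{-1/2})$. Using $t^2-t^4/12\le2(1-\cos t)\le t^2$, we get

$$\omega_-^2\ge2\lambda q^2\sum_{m\le\pi/|q|}\Big(\frac1m-\frac C{m^{3/2}}-\frac{q^2m}{12}\Big)\ge2\lambda q^2(\Lambda(q)-C).$$

This proves the first bound in (7) when $\Lambda(q)$ is large. Otherwise it follows from $G\le C/\omega$. ∎

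A *block* $B$ is a set of at most $N$ consecutive integers. Write $\bar u_B$ for the average of $u$ over $B$. If $|B|=\ell$, then $|\ell^{-1}\sum_{j\in B}e^{iqj}|\le\min(1,\pi/(\ell|q|))$.

**Proof of Theorem 2.** Lemma 5 gives

$$\mathbb E\bar u_B^2\le C\lambda^{-1/2}|B|^{-(1-s)/2}.\tag{9}$$

By (4) and Lemma 3, $\operatorname{Var}\xi(I)\le\frac13+4\mathbb Eu_0^2$. For $|B|=p$,

$$A_p(L)^{1/2}\ge\mathbb E\cos(2\pi\bar u_B)\ge1-2\pi^2\mathbb E\bar u_B^2.$$

This proves both inequalities.

For the limit laws we use the argument of [DD]. By stationarity of $u$ we may take $U$ uniform on $[0,1)$. Along a further subsequence, $(u_j)_{j\in\mathbb Z}$ converges in law to a stationary sequence that satisfies (9) and has $j+u_j$ nondecreasing. By Chebyshev's inequality, the expected number of labels $|j|>J$ with $x_j$ in a fixed compact set is $O(1/J)$, uniformly in $N$. The limit law is therefore $\int_0^1\mathsf P_\theta\,d\theta$, where $\mathsf P_\theta$ is the law of $\sum_j\delta_{j+\theta+u_j}$.

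By Birkhoff's theorem and (9), the one-sided averages of $u$ tend to $0$ almost surely. Let $Y_0\le Y_1\le\cdots$ be the points to the right of a bounded interval, and let $j_+$ be the label of $Y_0$. Then

$$\frac1n\sum_{k=0}^{n-1}(Y_k-k)\longrightarrow j_++\theta .$$

The fractional part of this limit recovers $\theta$, so the $\mathsf P_\theta$ are mutually singular. The points to the left similarly determine $j_-+\theta$, where $j_-$ is the last label on the left. Hence the exterior configuration determines the number $j_+-j_--1$ of points inside. This is number rigidity. ∎

From now on $s=1$.

## 5. The structure factor and proof of Theorem 1(c), (d)

For a smooth $N$-periodic function $f$, let $K_f=\sum_j\big(f(x_j)\partial_j+\frac12f'(x_j)\big)$. Norms of wave functions are taken in $L^2$ of one sector, with $\|\Psi\|=1$. The next lemma is a version of Puff's third-moment sum rule [Pu].

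**Lemma 6.** *Let $\omega_+(q)^2=2\lambda q^2\log_+(1/|q|)+C_\lambda(q^2+q^4)$, with $C_\lambda$ large enough. For $q\in Q_\infty$,*

$$\frac{S(q)}{q^2}\ge\frac1{2\omega_+(q)},\qquad\|K_{e^{iq\cdot}}\Psi\|^2\le\frac N2\,\omega_+(q).$$

*Proof. Step 1: kinetic energy.* By convexity and cyclic invariance, $W$ is minimal at $u=0$. Take the trial state $\prod_j\chi(x_j-j)$, with $\chi$ smooth and supported in $[-\frac14,\frac14]$. On its support, (1) and (3) give $W\le W(0)+C\lambda N$. So $E_0\le W(0)+C_\lambda N$. Cyclic invariance and Hardy's inequality then give

$$\|\partial_j\Psi\|^2\le C_\lambda,\qquad\mathbb E\,r_1^{-2}\le C_\lambda.\tag{10}$$

*Step 2: deformation.* Let $f(x)=\sin qx$. For small $t$ define $\Psi_t\in H^1_0$ by

$$\Psi_t\big((x_j+tf(x_j))_j\big)=\Psi(x)\prod_j(1+tf'(x_j))^{-1/2}.$$

Then $\|\Psi_t\|=1$, and $(\Psi_t-\Psi)/t\to-K_f\Psi$ in $L^2$. The energy of $\Psi_t$ is

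$$E(t)=\frac12\sum_j\int\frac{1}{(1+tf'(x_j))^2}\Big(\partial_j\Psi-\frac{tf''(x_j)\Psi}{2(1+tf'(x_j))}\Big)^2+\mathbb E\,W\big((x_j+tf(x_j))_j\big).$$

For small $t$ all interparticle distances change by a factor of at most $2$. So (1) and (10) justify differentiating twice. Using (3) and averaging over $U$,

$$E''(0)\le N\sum_{m\ge1}\mathbb E\big[v''(r_m)(1-\cos qr_m)\big]+C_\lambda N(q^2+q^4).$$

Now $2v''(r)(1-\cos qr)\le2\lambda\min(q^2/r,4/r^3)$. Put $m'=m-\sqrt m/2$. For the events $r_m\ge m'$ we use

$$\sum_m\min\big(q^2/m',4/m'^3\big)\le q^2\big(\log_+(1/|q|)+C\big).$$

For the complementary events, (7) gives $\mathbb P(r_m<m')\le Cm^{-5/2}$, and hence

$$\sum_m\mathbb E\big[r_m^{-1};\,r_m<m'\big]\le\|r_1^{-1}\|\sum_m\mathbb P(r_m<m')^{1/2}\le C_\lambda .$$

Thus $E''(0)\le N\omega_+^2/2$. Also $E'(0)=0$, since $E(t)\ge E(0)=E_0$.

*Step 3: moments.* Let $\Phi=q^{-1}\sum_j\cos(qx_j)\Psi$, so that $(H-E_0)\Phi=K_f\Psi$. Let $\nu_k$ be the moments of the spectral measure of $H-E_0\ge0$ in the vector $\Phi$. Then

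$$\nu_0=\frac{NS(q)}{2q^2},\qquad\nu_1=\frac12\mathbb E\sum_jf(x_j)^2=\frac N4,\qquad\nu_2=\|K_f\Psi\|^2.$$

The quadratic form of $H-E_0$ takes the value $E(t)-E_0$ at $\Psi_t-\Psi$. By its lower semicontinuity, $\nu_3\le E''(0)/2\le\nu_1\omega_+^2$. Hölder's inequality gives $\nu_1^3\le\nu_0^2\nu_3$ and $\nu_2^2\le\nu_1\nu_3$. These are the two claims, since $\|K_{e^{iq\cdot}}\Psi\|^2=2\nu_2$. ∎

**Proof of Theorem 1(c).** Lemma 3 turns our two one-sided bounds into asymptotics. Put $g=1/(2\omega)$ and $\eta=C_\lambda/(\omega\Lambda)$ on $Q$. Extend $g$, $\eta$ and $G$ by zero to $Q_\infty$. By Lemmas 5 and 6, both functions

$$g+\eta-G\qquad\text{and}\qquad S/q^2-g+\eta$$

are nonnegative. By Lemma 3, their normalized sums add up to $\frac1{12}+\frac2N\sum\eta$. This is $O(1)$, because shell $i$ contributes $O((i+1)^{-3/2})$. Therefore

$$\frac1N\sum_{Q_\infty}\big(|G-g|+|S/q^2-g|\big)=O(1).$$

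By (4), both variances equal $N^{-1}\sum_Q(1-\cos qy)/\omega(q)+O(1)$.

The terms with $|q|\le\pi/y$ contribute $O(1)$. On the remaining range, $1/\omega$ decreases in $|q|$ and is $O(y)$. The partial sums of $\cos qy$ are at most $1/\sin(\pi y/N)\le N/(2y)$ in absolute value. By Abel summation the cosine terms contribute $O(1)$. By monotonicity, what remains is

$$\frac1\pi\int_{\pi/y}^\pi\frac{dq}{\omega(q)}+O(1)=\frac1\pi\sqrt{\frac{2\log y}\lambda}+O(1).\qquad∎$$

**Proof of Theorem 1(d).** This is a Mermin–Wagner argument. Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$, and put

$$f_n(x)=\frac1n\sum_{k=n+1}^{2n}\chi(2^{-k}x).$$

Then $|q\hat f_n(q)|\le Cn^{-1}\min(1,4^n|q|,(2^n|q|)^{-1})$. Periodize $f_n$. The vectors $K_{e^{iq\cdot}}\Psi$ depend on $U$ through $e^{iqU}$, so they are orthogonal. Also $K_1\Psi=0$. Lemma 6 gives

$$\limsup_{N\to\infty}\|K_{f_n}\Psi\|^2\le\frac1{4\pi}\int|\hat f_n|^2\omega_+\,dq\le C_\lambda n^{-1/2}.$$

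Let $O(\xi)=\phi(\xi(h_1),\dots,\xi(h_r))$, where $h_i\in C_c^\infty$ and $\phi$ is real, smooth and bounded, with bounded gradient. Let $\tau_y$ denote translation, and put $\Gamma_N(y)=\mathbb EZ_y$ with $Z_y=O(\xi)O(\tau_{-y}\xi)$.

Take $n$ large, then $y$ large, then $N$ large. Then $f_n=1$ near the region seen by the first factor of $Z_y$, and $f_n=0$ near the region seen by the second. Stationarity and integration by parts give

$$|\Gamma_N'(y)|=\Big|\mathbb E\sum_jf_n(x_j)\partial_jZ_y\Big|=2|\langle K_{f_n}\Psi,Z_y\Psi\rangle|\le2\|O\|_\infty^2\|K_{f_n}\Psi\|.$$

Hence the correlation function $\Gamma$ of $O$ under $\mathsf P$ satisfies $\Gamma(y+t)-\Gamma(y)\to0$ as $y\to\infty$, for every $t$. Taking Cesàro means against $e^{-iky}$ shows that the spectral measure of $O$ has no atom at any $k\ne0$. These observables are dense in $L^2(\mathsf P)$, which proves (d). ∎

## 6. Schulz's law: proof of Theorem 1(a), (b)

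The small parameter at scale $2^k$ is

$$\varepsilon_k=(\lambda k)^{-1/4}\qquad(k\ge1).$$

Let $B,B'$ be blocks of length $2^k$ that differ by a shift of at most $K2^k$, with $K\ge1$. By (8),

$$\|\bar u_B-\bar u_{B'}\|^2\le CK^2\sum_{i\ge0}4^{-|i-k|}\big(\lambda(i+1)\big)^{-1/2}\le CK^2\varepsilon_k^2.\tag{11}$$

### 6.1 The stiffness of a block

Let $\gamma_B$ be the largest number such that, for all $z$,

$$\sum_{i<j\in B}v''(x_j-x_i)|z_j-z_i|^2\ge\gamma_B\sum_{j\in B}|z_j-\bar z_B|^2,$$

where $\bar z_B$ is the average of $z$ over $B$.

**Lemma 7.** *If $|B|=\ell=2^k\ge2$ and $Z$ is any random variable with $|Z|\le1$, then*

$$\mathbb E\big[|Z|^2\gamma_B^{-1/2}\big]\le C\ell\varepsilon_k^2\big(\|Z\|^2+\varepsilon_k^2\ell^{-2}\big).$$

*Proof.* For a power of two $t\in[2,\ell]$, let $Q_t(z)$ be the sum of $|z_j-z_i|^2$ over pairs in $B$ with $0<j-i<t$. Split $B$ into $P=2\ell/t$ consecutive pieces of length $t/2$.

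Join two points in different pieces by a path with one uniformly chosen point in each intermediate piece. By Cauchy–Schwarz, the sum of $|z_j-z_i|^2$ over any given pair of distinct pieces is at most $PQ_t(z)$. Pairs within a piece contribute at most $Q_t(z)$ in total. So

$$\ell\sum_B|z_j-\bar z_B|^2=\sum_{i<j}|z_j-z_i|^2\le P^3Q_t(z),$$

that is,

$$t^{-3}Q_t(z)\ge\frac1{8\ell^2}\sum_B|z_j-\bar z_B|^2 .$$

Let $R=\max_{i,j\in B}|u_i-u_j|$. If $R\le\sqrt\ell$, then by (1),

$$v''(x_j-x_i)\ge c\lambda\max(j-i,\sqrt\ell)^{-3}\ge c\lambda\sum_tt^{-3}\mathbf 1_{\{j-i<t\}},$$

where $t$ runs over the powers of two in $[\sqrt\ell,\ell]$. There are at least $k/2$ of them. So $\gamma_B\ge c\lambda k/\ell^2$, which means $\gamma_B^{-1/2}\le C\ell\varepsilon_k^2$.

If $R>\sqrt\ell$, then every $v''(x_j-x_i)$ is at least $c\lambda R^{-6}$, and so is $\gamma_B$. By (7), $\mathbb ER^{15}\le C\ell^2(k/\lambda)^{15/4}$. Therefore

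$$\mathbb E\big[\gamma_B^{-1/2};\,R>\sqrt\ell\big]\le C\lambda^{-1/2}\ell^{-6}\,\mathbb ER^{15}\le C\varepsilon_k^4/\ell.\qquad∎$$

Suppose that some blocks $B$ are disjoint modulo $N$, and that each vector $g_B$ is supported in $B$ and has sum zero. Then

$$\Big\langle\sum_B g_B,(W'')^{-1/2}\sum_B g_B\Big\rangle\le\sum_B\gamma_B^{-1/2}|g_B|^2.\tag{12}$$

Indeed, (3) gives $W''\ge\sum\gamma_B\Pi_B$, where the $\Pi_B$ are the mutually orthogonal projections onto such vectors. Hence $(W'')^{1/2}\ge\sum\gamma_B^{1/2}\Pi_B$. Now use $\langle g,T^{-1}g\rangle=\sup_z(2\operatorname{Re}\langle g,z\rangle-\langle z,Tz\rangle)$.

### 6.2 Concentration of the local amplitude

Fix $p=2^{n_0}$ with $n_0\ge0$. The constants $C$ below do not depend on $n_0$.

Let $B$ be a block of length $2^n$, where $n\ge n_0$ and $2^n\le N/2$. Divide it into consecutive cells of length $p$, and let $c(j)$ be the cell containing $j$. Define

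$$z_j=e^{2\pi i(\bar u_{c(j)}-\bar u_B)},\qquad F_B=2^{-n}\sum_{j\in B}z_j .$$

Thus $F_B$ is the crystalline amplitude of the block, with its mean phase removed. Put

$$a_n=\mathbb EF_B,\qquad\sigma_n=\|F_B-a_n\|,\qquad M_n=\max_{n_0\le k\le n}2^{-(n-k)/4}|a_k|.$$

Then $a_{n_0}=1$, $\sigma_{n_0}=0$ and $2^{-n/4}\le M_n\le1$. Also $M_k\le2^{(n-k)/4}M_n$ for $k\le n$.

For $n>n_0$ let $B_\pm$ be the two halves of $B$. Put $\delta_B=\pi(\bar u_{B_+}-\bar u_{B_-})$ and $d_n=\mathbb E\delta_B^2$. By (11), $d_n\le C\varepsilon_n^2$. We have the exact relation

$$F_B=\tfrac12\big(e^{i\delta_B}F_{B_+}+e^{-i\delta_B}F_{B_-}\big).\tag{13}$$

The amplitudes $a_n$ tend to zero, so we need a bound on the fluctuations relative to their size.

**Lemma 8.** $\sigma_n\le C\varepsilon_{n+1}^2M_n$.

*Proof.* The derivative $\partial F_B/\partial u_j$ equals $2\pi i\,2^{-n}(z_j-F_B)$ for $j\in B$, and vanishes elsewhere. Expand it in Haar functions:

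$$\nabla F_B=\sum_{k=n_0+1}^ng_k,\qquad g_k=2\pi i\,2^{-n}\sum_{B'}\zeta_{B'}\big(\mathbf 1_{B'_+}-\mathbf 1_{B'_-}\big).$$

Here $B'$ runs over the $2^{n-k}$ dyadic sub-blocks of length $2^k$, and

$$|\zeta_{B'}|=\tfrac12\big|e^{i\delta_{B'}}F_{B'_+}-e^{-i\delta_{B'}}F_{B'_-}\big|\le1.$$

In particular $\|\zeta_{B'}\|\le C\varepsilon_k|a_{k-1}|+\sigma_{k-1}$. By (12), Lemma 7 and $2^{-k}\le M_{k-1}$,

$$\mathbb E\langle g_k,(W'')^{-1/2}g_k\rangle\le C\,2^{k-n}\varepsilon_k^2\big(\varepsilon_kM_{k-1}+\sigma_{k-1}\big)^2 .$$

Proposition 4 and the triangle inequality give

$$\sigma_n\le C\sum_{k=n_0+1}^n2^{-(n-k)/2}\,\varepsilon_k\big(\varepsilon_kM_{k-1}+\sigma_{k-1}\big).$$

Let $Y_n=\max_{n_0\le k\le n}\sigma_k/(\varepsilon_{k+1}^2M_k)$, so that $Y_{n_0}=0$. Insert the bounds $M_{k-1}\le2^{(n-k+1)/4}M_n$ and $\varepsilon_k\le(n-k+2)^{1/4}\varepsilon_{n+1}$, and sum over $k$. This gives

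$$Y_n\le\max\big(Y_{n-1},\ C+C\varepsilon_{n+1}Y_{n-1}\big).$$

We have $C\varepsilon_{n+1}\le\frac12$ except for a bounded number of $n$. Hence $Y_n$ is bounded. ∎

### 6.3 The recursion

Take expectations in (13). Since $F_{B_\pm}-a_{n-1}$ is centred,

$$|a_n-a_{n-1}\mathbb E\cos\delta_B|\le\|\delta_B\|\,\sigma_{n-1}.$$

Borell's lemma gives $\mathbb E\delta_B^4\le Cd_n^2$, so $|\mathbb E\cos\delta_B-e^{-d_n/2}|\le C\varepsilon_n^4$. With Lemma 8 we obtain

$$|a_n-e^{-d_n/2}a_{n-1}|\le C_1\varepsilon_n^3M_{n-1}.\tag{14}$$

Choose $\varepsilon_*>0$, depending only on $b$ and $\min(\lambda,1)$, such that $\varepsilon_n\le\varepsilon_*$ implies $e^{-d_n/2}-C_1\varepsilon_n^3\ge2^{-1/4}$. Recall that $M_n=\max(|a_n|,2^{-1/4}M_{n-1})$. Whenever $\varepsilon_n\le\varepsilon_*$, (14) has two consequences:

* $M_n\le(e^{-d_n/2}+C_1\varepsilon_n^3)M_{n-1}$.
* If $M_{n-1}=|a_{n-1}|$, then $M_n=|a_n|\ge(e^{-d_n/2}-C_1\varepsilon_n^3)M_{n-1}$.

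It remains to sum the $d_k$. For $|B|=2^n$, the transport cost per particle from the block to its best-fitting lattice is

$$V_n=\mathbb E\,2^{-n}\sum_{j\in B}(u_j-\bar u_B)^2=2^{-2n-1}\sum_{i,j\in B}D(|i-j|).$$

Splitting $B$ into halves gives $V_n-V_{n-1}=d_n/(4\pi^2)$. Apply Theorem 1(c), using $0\le\sqrt{\log 2^n}-\sqrt{\log m}\le\sqrt{\log(2^n/m)}$ for $1\le m\le2^n$. For fixed $n_0$ this yields

$$\sum_{k=n_0+1}^nd_k=4\pi^2(V_n-V_{n_0})=\kappa\sqrt{\log2^n}+O(1).$$

Also $\sum_{k\le n}\varepsilon_k^3=O(n^{1/4})$. Iterating the two consequences of (14), we conclude that

$$M_n^2\le\exp\big(-\kappa\sqrt{\log2^n}+O(n^{1/4})\big)\quad\text{for every fixed }n_0,\tag{15}$$

$$|a_n|^2=M_n^2=\exp\big(-\kappa\sqrt{\log2^n}+O(n^{1/4})\big)\quad\text{if }\varepsilon_{n_0+1}\le\varepsilon_*.\tag{16}$$

For each $\lambda>0$, the condition in (16) holds for some $n_0$. Since $\varepsilon_*$ does not depend on $\lambda$ when $\lambda\ge1$, the condition holds with $n_0=0$, that is $p=1$, for all $\lambda\ge\lambda_0(b)$.

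### 6.4 General lengths

Let $t_j=\exp(2\pi i\,\bar u_{[j,j+p)})$. Then $A_p(L)=L^{-2}\|\sum_{j=1}^Lt_j\|^2$. Grouping indices modulo $p$ gives, for $k\ge n_0$,

$$\sum_{j=h+1}^{h+2^k}t_j=\frac{2^k}p\sum_{j=h+1}^{h+p}e^{2\pi i\bar u_{B_j}}F_{B_j},\qquad B_j=[j,j+2^k).\tag{17}$$

By Lemma 8, this sum has norm at most $C2^kM_k$. By binary expansion, any sum of fewer than $2^n$ consecutive $t_j$ has norm at most

$$p+C\sum_{n_0\le k<n}2^kM_k\le C_22^nM_n.$$

Fix an integer $K\ge\max(2,4C_2)$. Given a large $L\le N$, choose $n$ with $K\le L/2^n<2K$, and put $J=\lfloor L/2^n\rfloor$. Apply (17) with $k=n$ to the first $J$ runs of length $2^n$.

By (11) and Lemma 8, each resulting term $e^{2\pi i\bar u_{B_j}}F_{B_j}$ differs from $a_ne^{2\pi i\bar u_{B_1}}$ by at most $CK\varepsilon_nM_n$ in norm. For large $L$ it follows that

$$\Big|\,\Big\|\sum_{j=1}^Lt_j\Big\|-J2^n|a_n|\,\Big|\le J2^nM_n\big(CK\varepsilon_n+\tfrac14\big)\le\tfrac12J2^nM_n .$$

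Thus $A_p(L)\le4M_n^2$ always, and $A_p(L)\ge M_n^2/16$ when $M_n=|a_n|$. Together with (15) and (16), this proves (2) and part (b).

Finally, $\langle\rho(r)\rho(0)\rangle\,dr$ is the measure $\sum_{m\in\mathbb Z}\mathbb P(r_m\in dr)$. So the integral in part (a) equals

$$L^{-2}\sum_{m\in\mathbb Z}\mathbb E\big[(L-|r_m|)_+\cos2\pi r_m\big].$$

Replacing $(L-|r_m|)_+$ by $(L-|m|)_+$ gives $A_1(L)$. By (7), the error is at most

$$\frac2{L^2}\Big(\sum_{1\le m\le2L}\mathbb E|r_m-m|+L\sum_{m>2L}\mathbb P(r_m<m/2)\Big)\le\frac{C\log L}L .$$

This is negligible compared with (2). The proof of Theorem 1 is complete. ∎

## References

[AGL] M. Aizenman, S. Goldstein, J. L. Lebowitz, Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems, *J. Stat. Phys.* 103 (2001).

[AM] M. Aizenman, P. A. Martin, Structure of Gibbs states of one dimensional Coulomb systems, *Comm. Math. Phys.* 78 (1980).

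[BL1] H. J. Brascamp, E. H. Lieb, Some inequalities for Gaussian measures and the long-range order of the one-dimensional plasma, in *Functional Integration and its Applications*, Clarendon Press, 1975.

[BL2] H. J. Brascamp, E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976), Section 6.

[Bon] M. Boninsegni, Ground state correlations in the one-dimensional Fermi one-component plasma, arXiv:2605.26420.

[Bor] C. Borell, Convex measures on locally convex spaces, *Ark. Mat.* 12 (1974).

[CSS] M. Casula, S. Sorella, G. Senatore, Ground state properties of the one dimensional Coulomb gas, arXiv:cond-mat/0607130.

[DD] D. Dereudre, R. Digneaux, Rigidity of one-dimensional point processes via optimal transport, arXiv:2510.17257.

[F] G. Fano, F. Ortolani, A. Parola, L. Ziosi, Unscreened Coulomb repulsion in the one dimensional electron gas, arXiv:cond-mat/9909140.

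[HS] B. Helffer, J. Sjöstrand, On the correlation for Kac-like models in the convex case, *J. Stat. Phys.* 74 (1994).

[JJ] S. Jansen, P. Jung, Wigner crystallization in the quantum 1D jellium at all densities, *Comm. Math. Phys.* 331 (2014).

[K] H. Kunz, The one-dimensional classical electron gas, *Ann. Phys.* 85 (1974).

[LD] R. M. Lee, N. D. Drummond, Ground state properties of the one-dimensional electron liquid, arXiv:1102.3854.

[P] Y. R. Pei, Uniform displacement bounds and Gibbs limits for periodic one-dimensional Riesz gases, arXiv:2609.28503.

[Pu] R. D. Puff, Application of sum rules to the low-temperature interacting boson system, *Phys. Rev.* 137 (1965), A406.

[S] H. J. Schulz, Wigner crystal in one dimension, *Phys. Rev. Lett.* 71 (1993), 1864; arXiv:cond-mat/9301007, equation (10).
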